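# The query complexity of tolerant monotonicity and unateness testing is $2^{\widetilde\Theta(n^{1/4})}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix any constants $0<\varepsilon_0<\varepsilon_1<1/2$. We show that deciding whether $f:\{0,1\}^n\to\{0,1\}$ is $\varepsilon_0$-close to monotone or $\varepsilon_1$-far from monotone requires $2^{\Omega(n^{1/4})}$ adaptive queries, and that $2^{O(n^{1/4}\log n)}$ non-adaptive queries suffice. The same bounds hold for unateness. The best previous adaptive lower bounds were at most linear in $n$, and the best previous upper bound was $2^{\widetilde O(\sqrt n)}$.

## 1. Introduction

A function on $\{0,1\}^n$ is *monotone* if it is nondecreasing in every variable. It is *unate* if, in each variable, it is either nondecreasing or nonincreasing. The distance between Boolean functions is $\mathrm{dist}(f,g)=\Pr_x[f(x)\ne g(x)]$ for uniform $x$.

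An *$(\varepsilon_0,\varepsilon_1)$-tolerant tester* for a property [PRR06] is a randomized algorithm that queries $f:\{0,1\}^n\to\{0,1\}$. With probability at least $2/3$, it must accept if the distance from $f$ to the property is at most $\varepsilon_0$, and reject if that distance is at least $\varepsilon_1$. It is *non-adaptive* if it chooses all its queries in advance.

For $\varepsilon_0=0$ and constant $\varepsilon_1$, both properties are testable with polynomially many queries. Levi and Waingarten [LW19] highlighted the question of whether this remains true when $\varepsilon_0=\Theta(\varepsilon_1)$.

### Previous results

To my knowledge, the best known bounds for constant $\varepsilon_0,\varepsilon_1$ were as follows. Each lower bound holds for suitably chosen constants.

| | Monotonicity | Unateness |
|---|---|---|
| Adaptive lower bound | $\Omega(n^{1/2-c})$ for any $c>0$ [CCC+25] | $\widetilde\Omega(n)$ [LW19] |
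| Non-adaptive lower bound | $2^{\Omega(n^{1/4})}$ [CDL+24] | $2^{\Omega(n^{1/4})}$ [CDL+24] |
| Upper bound | $2^{\widetilde O(\sqrt n)}$ | $2^{\widetilde O(\sqrt n)}$ |

The upper bounds come from agnostic learning [BT96, KKMS08]. The adaptive lower bound for monotonicity is inherited from non-tolerant testing.

Pallavoor, Raskhodnikova and Waingarten [PRW22] proved the first exponential non-adaptive lower bounds, for $\varepsilon_1=\Theta(1/\sqrt n)$. They asked whether adaptivity helps in approximating the distance to monotonicity. Chen, De, Li, Nadimpalli and Servedio [CDL+24] asked where the non-adaptive complexity lies between $2^{n^{1/4}}$ and $2^{\sqrt n}$.

### New results

**Theorem 1 (adaptive lower bound).** For every $\varepsilon_1\in(0,1/2)$ there are $c>0$ and $n_0$ such that the following holds for all $n\ge n_0$ and all $\varepsilon_0\in[0,\varepsilon_1)$. Suppose an adaptive algorithm accepts every function that is $\varepsilon_0$-close to monotone and rejects every function that is $\varepsilon_1$-far from unate, each with probability at least $2/3$. Then it makes at least
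$$c\cdot 2^{\,c\,\varepsilon_0 n^{1/4}}$$
queries.

**Theorem 2 (non-adaptive upper bound).** Let $0\le\varepsilon_0<\varepsilon_1\le 1/2$ and $\Delta=\varepsilon_1-\varepsilon_0$. Monotonicity and unateness both have non-adaptive $(\varepsilon_0,\varepsilon_1)$-tolerant testers making
$$(n/\Delta)^{O\left(1+n^{1/4}\sqrt{\varepsilon_0\varepsilon_1}/\Delta^{3/2}\right)}$$
queries.

Monotone functions are unate, so Theorem 1 applies to testers for either property.

**Corollary 3.** For all constants $0<\varepsilon_0<\varepsilon_1<1/2$, the query complexity of $(\varepsilon_0,\varepsilon_1)$-tolerant testing is $2^{\widetilde\Theta(n^{1/4})}$. This holds for both monotonicity and unateness, and for both adaptive and non-adaptive testers.

The theorems also apply to non-constant parameters.

- For $0<\kappa<1/4$, distinguishing distance at most $n^{-1/4+\kappa}$ from distance at least $0.49$ takes $2^{\Omega(n^\kappa)}$ adaptive queries.
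- For each $\varepsilon\ge1/\sqrt n$, [CDL+24] proves a non-adaptive lower bound of $2^{\Omega(n^{1/4}/\sqrt\varepsilon)}$ for some $\varepsilon_0,\Delta=\Theta(\varepsilon)$. Theorem 2 matches it throughout this range, up to a factor $O(\log n)$ in the exponent.

### Ideas

**Lower bound.** Like [BB16, CDL+24], we start from Talagrand's random DNF [Tal96]. Like [PRW22, CDL+24], we place violations of monotonicity in a set of "action" variables. Those two constructions rely on hiding one global action set, which adaptive queries can search for. Ours remains hard even if the algorithm learns everything about each term it encounters.

Our function is a union of *pieces*. A piece is the part of a subcube $\{x_T=\mathbf 1\}$ on which the piece's own action set $A$ has low weight. To restore monotonicity, one can delete the piece or fill in the rest of its subcube. When the pieces are independent, any repair is expensive.

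In the close instances, the pieces instead come in large clusters that share the set $T\cup A$. The missing upper parts of the subcubes in a cluster overlap so heavily that filling them all in is cheap. Yet the pieces themselves are so sparse that an algorithm cannot find two from the same cluster. The geometry resembles Besicovitch's construction of heavily overlapping tubes with disjoint extensions.

**Upper bound.** The directed Poincaré inequality of Fei and Ferreira Pinto Jr. [FF25] lets us replace the monotonicity constraints by a convex penalty. The noise operator with rate about $1/\sqrt n$ barely changes a monotone Boolean function, and composing with it reduces the smoothness parameter of the penalty from $O(n)$ to $O(\sqrt n)$. Nesterov's accelerated gradient method [Nes83] then needs only $O(n^{1/4})$ steps. Each step computes a value from $\mathrm{poly}(n)$ values of the previous step, so the computation can be simulated locally, in the manner of Parnas and Ron [PR07].

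## 2. Preliminaries

The cube carries the uniform probability measure. We write $\langle u,v\rangle=\mathbb E[uv]$, $\|u\|^2=\langle u,u\rangle$ and $\|u\|_1=\mathbb E|u|$. The Hamming weight of $x$ on a set $S$ of coordinates is $|x_S|$, and $e_i$ is the $i$-th unit vector.

Let $a_-=\max(-a,0)$ and $\partial_iu(x)=u(x^{i\to1})-u(x^{i\to0})$. Define
$$\mathcal I(u)=\frac14\sum_i\|\partial_iu\|^2=\sum_S|S|\,\hat u(S)^2,\qquad \mathcal E(u)=\frac14\sum_i\|(\partial_iu)_-\|^2 .$$

Besides Hoeffding's inequality, we use the following known facts.

**(F1) Directed Poincaré inequality [FF25].** For every $u:\{0,1\}^n\to\mathbb R$ there is a monotone $g:\{0,1\}^n\to\mathbb R$ with $\|u-g\|^2\le\mathcal E(u)$.

**(F2) Violation matchings [FLN+02].** If a Boolean $f$ has distance $d$ from monotone, there are $d2^n$ disjoint pairs $x\le y$ with $f(x)=1$ and $f(y)=0$. (The number $d2^n$ is the size of a minimum vertex cover in the bipartite graph of such pairs, so König's theorem applies.)

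**(F3) Total influence [BT96].** Every monotone Boolean $g$ satisfies $\sum_i\Pr_x[g(x)\neq g(x\oplus e_i)]\le\sqrt n$.

**(F4) Harris's inequality.** If $u$ is nonincreasing and $g$ is nondecreasing in every variable, then $\mathbb E[ug]\le\mathbb E[u]\,\mathbb E[g]$.

**(F5) McDiarmid's inequality.** Let $Y$ be a function of $N$ independent variables, and suppose that changing any one of them changes $Y$ by at most $a$. Then $\Pr[Y\ge\mathbb EY+t]\le\exp(-2t^2/(Na^2))$ for $t>0$.

Sections 3 and 4 are independent, and their notation is local to each.

## 3. Proof of Theorem 1

We construct two distributions of functions on $m=\lfloor n/k\rfloor$ variables, and at the end take the OR of $k$ copies. Here $k\ge10$ is an integer depending only on $\varepsilon_1$, chosen in Section 3.5.

### 3.1 The construction

Choose constants depending only on $k$, in this order:

- $\alpha\ge1$ with $e^{-2(\alpha-1)^2}\le k^{-3}$;
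- $\beta_0=\frac12\Pr[\mathcal N(0,1)\le-2\alpha]$;
- $\gamma>0$ with $2(e^{4\gamma^2}-1)\le\beta_0^2k^{-2}$ and $e^{-2/\gamma^2}\le k^{-2}$.

Throughout, $n$ is sufficiently large in terms of $k$. Put
$$s=\lfloor\gamma\sqrt m\rfloor,\qquad r=\lfloor s/2-\alpha\sqrt s\rfloor,\qquad \beta=\Pr[\mathrm{Bin}(s,\tfrac12)\le r],\qquad v=\beta2^{-s}.$$
By the central limit theorem, $\beta\ge\beta_0$.

A *piece* is a pair $(T,A)$ of disjoint $s$-element subsets of $[m]$. Its *support* is $W=T\cup A$, and its *term* is the condition $x_T=\mathbf 1$. It defines the set
$$V=\{x\in\{0,1\}^m:\ x_T=\mathbf 1,\ |x_A|\le r\},$$
which has measure $v$.

For $0\le j\le s$ let
$$\pi_j=\binom{s+j}{s}\Big/\binom{2s}{s}=\binom sj\Big/\binom{2s}{s+j}.$$
If $|x_W|=s+j$, then $\pi_j$ is the probability that a uniform $s$-subset $T\subset W$ has $x_T=\mathbf 1$. For $j<s$ we have $\pi_{j+1}/\pi_j=(s+j+1)/(j+1)\ge2$.

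Let $b$ be an integer with $0\le b\le\sqrt s$, and set $K=\lceil1/\pi_{r+b}\rceil$. Then
$$K\pi_r\le2^{1-b},\qquad 1/\pi_{r+b+i}\le 2^{-i}K\quad(0\le i\le s-r-b).\tag{1}$$

Since $r/s\to1/2$, Stirling's formula gives $\binom{s+r}{s}=(27/4)^{s/2+o(s)}$. Hence, uniformly in $b$,
$$Kv\le \frac{2\cdot 2^{-s}}{\pi_r}\le \frac{2\cdot2^s}{\binom{s+r}{s}}=o(1).$$
Let $N$ be the least multiple of $K$ with $Nv\ge(\ln2)/k$. Then
$$\mu:=Nv=\frac{\ln2}{k}+o(1)\le\frac1k .$$

Call $x$ *heavy* if $|x|>m/2+m/s$, and *light* otherwise. By Hoeffding's inequality, the heavy points have measure at most $e^{-2m/s^2}\le k^{-2}$.

A list of $N$ pieces, with sets $V_1,\dots,V_N$, defines a Boolean function by
$$f(x)=1\iff x\text{ is heavy, or }x\in V_1\cup\dots\cup V_N .$$
The two distributions differ in how the list is drawn.

- **$\mathcal D_{\rm no}$:** Draw $N$ independent uniform pieces.
- **$\mathcal D_{\rm yes}$:** Draw $N/K$ independent *clusters*. To draw a cluster, choose a uniform $2s$-subset $W\subset[m]$, and then $K$ independent uniform pieces with support $W$.

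In both cases, each individual piece is uniformly distributed.

### 3.2 Clustered pieces are close to monotone

**Lemma 4.** Every $f$ in the support of $\mathcal D_{\rm yes}$ has distance at most $\dfrac{b+1}{k\beta_0\sqrt s}$ from monotone.

*Proof.* Let $g(x)=1$ exactly when $x$ is heavy or satisfies the term of some piece. Then $g$ is monotone and $g\ge f$. If $g(x)\ne f(x)$, then $x$ satisfies a term from some cluster, and the support $W$ of that cluster has $|x_W|=s+j$ with $r<j\le s$.

Fix a cluster and such a $j$, and consider the layer $\{x:|x_W|=s+j\}$. Each term of the cluster is satisfied on a subset of this layer of measure
$$2^{-2s}\binom sj\le \frac{2^{-s}}{\sqrt s}.$$
That subset is a $\pi_j$ fraction of the layer. So the union of these $K$ subsets has measure at most
$$\frac{2^{-s}}{\sqrt s}\,\min\{K,\ 1/\pi_j\}.$$

By (1), $\sum_{j>r}\min\{K,1/\pi_j\}\le(b+1)K$. Summing over the $N/K$ clusters gives
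$$\mathrm{dist}(f,g)\le \frac{N2^{-s}(b+1)}{\sqrt s}.$$
Finally, $N2^{-s}=\mu/\beta\le1/(k\beta_0)$. ∎

### 3.3 Adaptive algorithms cannot detect the clusters

**Lemma 5.** For any adaptive algorithm making at most $Q$ queries, the acceptance probabilities under $\mathcal D_{\rm yes}$ and $\mathcal D_{\rm no}$ differ by at most $8Q^22^{-b}/\beta_0$.

*Proof.* We start with two bounds for a uniform piece. For every light $x$,
$$\Pr[x\in V]\le(|x|/m)^s\le 2^{-s}(1+2/s)^s\le e^22^{-s}=:p .\tag{2}$$
Note that $Np\le e^2/(k\beta_0)\le1/\beta_0$. Next, for every $x$ and every value of the support $W$,
$$\Pr[x\in V\mid W]\le\pi_r .\tag{3}$$
Indeed, this probability is zero unless $|x_W|=s+j$ with $0\le j\le r$, in which case it equals $\pi_j$.

We pass from $\mathcal D_{\rm yes}$ to $\mathcal D_{\rm no}$ in $N/K$ steps. Each step replaces one cluster by $K$ independent pieces. Consider one step, and fix the algorithm's randomness and the other $N-K$ pieces. What remains is a deterministic algorithm making at most $Q$ membership queries to a set $V_1\cup\dots\cup V_K$. We may assume that it queries only light points, since $f=1$ on heavy points.

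For any set $U$, let $a(U)\in\{0,1\}$ be this algorithm's output on oracle $U$, and let $X(U)$ be the set of points it queries. Complementing the output if necessary, assume $a(\emptyset)=0$. Let $D$ be the number of ordered pairs $i\ne j$ such that
$$V_i\cap X(\emptyset)\neq\emptyset\qquad\text{and}\qquad V_j\cap\big(X(\emptyset)\cup X(V_i)\big)\ne\emptyset .$$
We claim that
$$\Big|\,a(V_1\cup\dots\cup V_K)-\sum_{i=1}^Ka(V_i)\Big|\le D.\tag{4}$$

Let $h$ be the number of indices $i$ for which $V_i$ meets $X(\emptyset)$. All other indices have $a(V_i)=0$.

- If $h=0$, the left side of (4) is zero.
- If $h\ge2$, the left side is at most $h\le h(h-1)\le D$.
- If $h=1$, with index $i$, the left side is at most $1$, which suffices when $D\geq 1$. When $D=0$, no other $V_j$ meets $X(V_i)$. The runs on $V_i$ and on the union then coincide, so the left side is zero.

This proves (4).

The expectation of $\sum_ia(V_i)$ is the same for a cluster as for independent pieces, because each piece has the same marginal distribution. Moreover, in both cases
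$$\mathbb ED\le K^2\cdot Qp\cdot2Q\pi_r .$$
To see this, fix $i\ne j$. By (2), $V_i$ meets $X(\emptyset)$ with probability at most $Qp$. Now condition on piece $i$ and on the support of piece $j$. The set $X(\emptyset)\cup X(V_i)$ is then fixed and has at most $2Q$ points. Piece $j$ is still uniform given its support, so (3) applies to each of these points.

By (4), one step therefore changes the acceptance probability by at most $4K^2Q^2p\pi_r$. By (1), the $N/K$ steps together change it by at most
$$4Q^2(Np)(K\pi_r)\le8Q^22^{-b}/\beta_0.\qquad∎$$

### 3.4 Independent pieces do not correlate with unate functions

**Lemma 6.** With probability $1-o(1)$, a function $f\sim\mathcal D_{\rm no}$ satisfies $|\mathbb E_xf-\mu|\le3/k^2$ and
$$\mathrm{Cov}(f,g)\le6/k^2\qquad\text{for every unate }g:\{0,1\}^m\to[0,1].$$

*Proof.* Say that $g$ has *orientation* $R\subseteq[m]$ if it is nonincreasing in the variables of $R$ and nondecreasing in the others.

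Fix $R$. For a piece $(T,A)$, let $\psi$ be the result of averaging $\mathbf 1_V$ over the variables in $S=(T\cap R)\cup(A\setminus R)$. Explicitly,
$$\psi(x)=2^{-|T\cap R|}\cdot\mathbf 1[x_{T\setminus R}=\mathbf 1]\cdot\Pr\big[\,|x_{A\cap R}|+\mathrm{Bin}(|A\setminus R|,\tfrac12)\le r\,\big].\tag{5}$$
This function is nonnegative, has mean $v$, and depends only on $x_W$.

The function $\mathbf 1_V$ is nondecreasing in the variables of $T$ and nonincreasing in those of $A$. So if $g$ has orientation $R$, then $g$ and $\mathbf 1_V$ have opposite directions in every variable of $S$. Fix the variables outside $S$, negate those in $T\cap R$, and apply (F4). Averaging over the fixed variables gives
$$\langle\mathbf 1_V,g\rangle\le\langle\psi,g\rangle .\tag{6}$$

Let $\Psi_R=\psi_1+\dots+\psi_N$ be the sum of these functions over the $N$ pieces. We show that $\Psi_R$ is nearly constant. In Steps 1–4, $\mathbb E$ denotes expectation over the pieces.

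*Step 1: a uniform piece satisfies $\mathbb E\|\psi\|^2\le v/k^3$.*

Since $\|\psi\|^2\le v\max_x\psi(x)$, it suffices to show that $\mathbb E[\max_x\psi(x)\mid W]\le k^{-3}$ for every $W$.

If $|W\cap R|\le\sqrt s$, the last factor in (5) is at most
$$\Pr[\mathrm{Bin}(s,\tfrac12)\le r+\sqrt s]\le e^{-2(\alpha-1)^2}\le k^{-3}.$$

If $|W\cap R|>\sqrt s$, we use the first factor. Generate $T$ by pairing up $W$ uniformly at random and choosing a random element of each pair. Given the pairing, a pair with one element of $R$ contributes a factor $3/4$ to $\mathbb E\,2^{-|T\cap R|}$. A pair with two contributes $1/2\le(3/4)^2$. Therefore
$$\mathbb E[2^{-|T\cap R|}\mid W]\le(3/4)^{\sqrt s}\le k^{-3}.$$

*Step 2: for two independent uniform pieces, both $\mathbb E\langle\psi,\psi'\rangle$ and $\mathbb E\langle\mathbf 1_V,\mathbf 1_{V'}\rangle$ are at most $v^2(1+k^{-2})$.*

Let $J=|W\cap W'|$. If $J=0$, both inner products equal $v^2$. In general, dropping the factors that involve $A$ and $A'$ bounds both by $2^{-|T\cup T'|}\le2^{-2s+J}$. Conditioning on $W$, we have
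$$\mathbb E\,2^J=\sum_{U\subseteq W}\Pr[U\subseteq W']\le(1+2s/m)^{2s}\le e^{4\gamma^2}.$$
Since $2^J\mathbf 1[J\ge1]\le2(2^J-1)$, both expectations are at most
$$v^2+2^{-2s}\cdot2(e^{4\gamma^2}-1)\le v^2(1+k^{-2}).$$

*Step 3: with probability $1-o(1)$, $\|\Psi_R-\mu\|_1\le3/k^2$ for all $R$ simultaneously.*

The function $\Psi_R$ always has mean $\mu$. By Steps 1 and 2,
$$\mathbb E\|\Psi_R-\mu\|^2\le\frac{\mu}{k^3}+\frac{\mu^2}{k^2}\le\frac2{k^4}.$$
Hence $\mathbb E\|\Psi_R-\mu\|_1\le2/k^2$. Changing one piece changes $\|\Psi_R-\mu\|_1$ by at most $2v$. By (F5),
$$\Pr\big[\|\Psi_R-\mu\|_1>3/k^2\big]\le\exp\Big(-\frac1{2k^4Nv^2}\Big)\le\exp\Big(-\frac{2^s}{2k^3}\Big).$$
Since $s=\Theta(\sqrt m)$, this is $o(2^{-m})$. A union bound over the $2^m$ sets $R$ completes the step.

*Step 4: with probability $1-o(1)$, the sum $Z=\sum_i\mathbf 1_{V_i}$ satisfies $\|f-Z\|_1\le3/k^2$.*

Let $\Gamma=\|Z-\mathbf 1[Z\ge1]\|_1=\mu-\Pr_x[Z(x)\ge1]$. Pointwise, $Z-\mathbf 1[Z\ge1]\le\binom Z2$. So Step 2 gives
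$$\mathbb E\,\Gamma\le\tfrac12\mu^2(1+k^{-2})\le k^{-2}.$$
Changing one piece changes $\Gamma$ by at most $v$. By (F5), $\Gamma\le2/k^2$ with probability $1-o(1)$. Finally, $f$ differs from $\mathbf 1[Z\ge1]$ only on heavy points, which have measure at most $k^{-2}$.

*Conclusion.* Suppose the events of Steps 3 and 4 hold. Since $Z$ has mean $\mu$, we get $|\mathbb E_xf-\mu|\le3/k^2$. If $g$ takes values in $[0,1]$ and has orientation $R$, then (6) gives
$$\mathrm{Cov}(f,g)\le\|f-Z\|_1+\langle Z-\mu,g\rangle\le\frac3{k^2}+\langle\Psi_R-\mu,g\rangle\le\frac6{k^2}.\qquad∎$$

### 3.5 Completing the proof

Split the $n$ variables into blocks $x^{(1)},\dots,x^{(k)}$ of size $m$, leaving any remaining variables unused. Given $f$, define
$$F(x)=f(x^{(1)})\vee\dots\vee f(x^{(k)}).$$
One query to $F$ can be answered with $k$ queries to $f$.

**The far case.** Suppose $f$ satisfies the conclusion of Lemma 6, and let $\nu=\mathbb E_xf$. Then $\nu=(\ln2)/k+O(k^{-2})$, so
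$$\mathbb EF=1-(1-\nu)^k=\tfrac12+O(1/k),$$
with absolute implied constants.

Let $G:\{0,1\}^n\to\{0,1\}$ be unate. For $0\le i\le k$ put
$$a_i=(1-\nu)^i\;\mathbb E_x\Big[G(x)\prod_{j>i}\big(1-f(x^{(j)})\big)\Big].$$
Then $\mathrm{Cov}(F,G)=a_k-a_0$. Also $a_i-a_{i-1}=(1-\nu)^{i-1}\mathrm{Cov}(f,g_i)$, where
$$g_i(y)=\mathbb E_x\Big[G(x)\prod_{j>i}\big(1-f(x^{(j)})\big)\ \Big|\ x^{(i)}=y\Big].$$

The function $g_i$ takes values in $[0,1]$. It is unate, because it is a nonnegative combination of restrictions of $G$ to block $i$, and these restrictions share an orientation. Lemma 6 therefore gives $\mathrm{Cov}(F,G)\le6/k$. Consequently
$$\mathrm{dist}(F,G)=\mathbb EF\,(1-\mathbb EG)+(1-\mathbb EF)\,\mathbb EG-2\,\mathrm{Cov}(F,G)\ge\frac12-\frac Ck$$
for an absolute constant $C$. Fix $k\ge10$ with $1/2-C/k>\varepsilon_1$. Then for $f\sim\mathcal D_{\rm no}$, the function $F$ is $\varepsilon_1$-far from unate with probability $1-o(1)$.

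**The close case.** Set $b=\lfloor\varepsilon_0\beta_0\sqrt s\rfloor-1$. If $b<0$, then $\varepsilon_0n^{1/4}$ is bounded in terms of $k$, and the theorem holds for small $c$ because at least one query is needed.

Otherwise $0\le b\le\sqrt s$. For $f\sim\mathcal D_{\rm yes}$, replace each copy of $f$ in $F$ by the monotone function from Lemma 4. This shows that $F$ has distance at most $(b+1)/(\beta_0\sqrt s)\le\varepsilon_0$ from monotone.

**The query bound.** A $q$-query algorithm as in the theorem thus distinguishes $\mathcal D_{\rm yes}$ from $\mathcal D_{\rm no}$ using $kq$ queries, with advantage at least $1/3-o(1)\ge1/4$. By Lemma 5,
$$q\ge\frac1k\sqrt{\frac{\beta_0}{32}}\;2^{b/2}.$$
Since $b\ge\varepsilon_0\beta_0\sqrt s-2$ and $\sqrt s=\Theta(n^{1/4})$, Theorem 1 follows. ∎

## 4. Proof of Theorem 2

Set
$$\lambda=\frac{2\varepsilon_1}{\Delta},\qquad \delta=\frac{\Delta}{16\sqrt n},\qquad \Lambda=\frac{3\lambda\sqrt n}{\Delta},\qquad t=1+\Big\lfloor\frac{10\,n^{1/4}\sqrt{\varepsilon_0\varepsilon_1}}{\Delta^{3/2}}\Big\rfloor .$$
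Note that $2\le\lambda\le1/\Delta$.

### 4.1 A sparse noise operator

Let $z\in\{0,1\}^n$ have independent bits, each equal to $1$ with probability $\delta$, and let $Hu(x)=\mathbb E_z\,u(x\oplus z)$. The operator $H$ has eigenvalue $(1-2\delta)^{|S|}$ on the character $\chi_S(x)=(-1)^{|x_S|}$. It preserves monotonicity, because $\partial_iHu=(1-2\delta)H\partial_iu$.

We sparsify $H$ by the standard sampling argument for Cayley graphs (cf. [AR94]).

**Lemma 7.** Let $M=\lceil2(n+2)/\delta^2\rceil$. There are $z_1,\dots,z_M\in\{0,1\}^n$ such that the operator $Pu(x)=\frac1M\sum_{a=1}^Mu(x\oplus z_a)$ satisfies, for all $u$,
$$\|Pu-Hu\|\le\delta\|u\|\qquad\text{and}\qquad\mathcal I(Pu)\le\frac{3\sqrt n}{\Delta}\|u\|^2 .$$

*Proof.* Take independent copies of $z$. The eigenvalue of $P$ on $\chi_S$ is $p_S=\frac1M\sum_a\chi_S(z_a)$. By Hoeffding's inequality and a union bound,
$$|p_S-(1-2\delta)^{|S|}|\le\delta\quad\text{for all }S,$$
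except with probability at most $2^{n+1}e^{-M\delta^2/2}<1$. Fix a choice for which this holds. The first claim follows.

For the second, use $ye^{-4\delta y}\le1/(4e\delta)$ to get, for every $S$,
$$|S|\,p_S^2\le2|S|e^{-4\delta|S|}+2n\delta^2\le\frac1{2e\delta}+2n\delta^2\le\frac{3\sqrt n}{\Delta}.\qquad∎$$

Fix this $P$, which does not depend on $f$. It is self-adjoint. It also maps the set $\mathcal K$ of all functions $\{0,1\}^n\to[0,1]$ into itself.

### 4.2 A smooth convex relaxation

For a Boolean input $f$, define
$$\Phi(h)=\mathbb Ef+\langle1-2f,Ph\rangle+\lambda\,\mathcal E(Ph).$$
Since $f$ is Boolean, for $h\in\mathcal K$ we have
$$\Phi(h)=\|f-Ph\|_1+\lambda\,\mathcal E(Ph).$$
The functional $\Phi$ is convex and differentiable. Its gradient with respect to $\langle\cdot,\cdot\rangle$ is
$$\nabla\Phi(h)=P\big(1-2f+\lambda L(Ph)\big),\qquad\text{where}\quad L(u)(x)=\sum_i(1-2x_i)\,(\partial_iu(x))_- .\tag{7}$$

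**Lemma 8.**

(a) If $f$ is $\varepsilon_1$-far from monotone, then $\Phi(h)\ge\varepsilon_0+3\Delta/4$ for all $h\in\mathcal K$.

(b) If $g$ is a monotone Boolean function with $\mathrm{dist}(f,g)\le\varepsilon_0$, then $\Phi(g)\le\varepsilon_0+\Delta/4$.

(c) For all $h$ and $w$, we have $\Phi(h+w)\le\Phi(h)+\langle\nabla\Phi(h),w\rangle+\Lambda\|w\|^2$.

*Proof.* (a) Let $d\ge\varepsilon_1$ be the distance of $f$ from monotone, and let $u=Ph$. By (F1), there is a monotone real-valued $g$ with $\|u-g\|^2\le\mathcal E(u)$.

Let $X$ be the set of endpoints of the pairs given by (F2). It has measure $2d$. Each pair $x\le y$ satisfies
$$|f(x)-g(x)|+|f(y)-g(y)|\ge1-g(x)+g(y)\ge1 .$$
Summing over the pairs, and then applying Cauchy–Schwarz and AM–GM,
$$d\le\mathbb E\big[\mathbf 1_X|f-g|\big]\le\|f-u\|_1+\sqrt{2d\,\mathcal E(u)}\le\|f-u\|_1+\lambda\mathcal E(u)+\frac d{2\lambda}.$$
Hence $\Phi(h)\ge(1-\frac1{2\lambda})\varepsilon_1=\varepsilon_1-\Delta/4=\varepsilon_0+3\Delta/4$.

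(b) Move from a uniform $x$ to $x\oplus z$ one coordinate at a time. Given $z$, each intermediate point is uniform. So (F3) gives
$$\|g-Hg\|_1\le\Pr_{x,z}[g(x)\ne g(x\oplus z)]\le\delta\sqrt n=\Delta/16 .$$
By Lemma 7, $\|Hg-Pg\|_1\le\delta\le\Delta/16$.

Since $Hg$ is monotone, $(\partial_iPg)_-\le|\partial_i(Pg-Hg)|$ pointwise. Therefore
$$\lambda\mathcal E(Pg)\le\lambda\,\mathcal I(Pg-Hg)\le\lambda n\delta^2\le\Delta/256 .$$
Adding these three bounds to $\|f-g\|_1\le\varepsilon_0$ proves (b).

(c) All real $a,a'$ satisfy $((a+a')_-)^2\le(a_--a')^2$. Apply this with $a=\partial_iPh(x)$ and $a'=\partial_iPw(x)$, sum over $i$, and average over $x$. The result is
$$\Phi(h+w)\le\Phi(h)+\langle\nabla\Phi(h),w\rangle+\lambda\,\mathcal I(Pw).$$
By Lemma 7, the last term is at most $\Lambda\|w\|^2$. ∎

### 4.3 Accelerated descent

We use a standard form of Nesterov's method [Nes83, Tse08]. Start with $h_0=w_0=f$. For $j=0,\dots,t-1$, put $\theta_j=2/(j+2)$ and
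$$\begin{aligned}
y_j&=(1-\theta_j)h_j+\theta_jw_j,\\
w_{j+1}&=\mathrm{clip}\Big(w_j-\frac{j+1}{4\Lambda}\nabla\Phi(y_j)\Big),\\
h_{j+1}&=(1-\theta_j)h_j+\theta_jw_{j+1}.
\end{aligned}\tag{8}$$
Here $\mathrm{clip}$ replaces each value by the nearest point of $[0,1]$. All iterates lie in $\mathcal K$.

We include the usual convergence proof, because we need it for a comparison point that may not minimize $\Phi$.

**Lemma 9.** For every $g\in\mathcal K$, we have $\Phi(h_t)\le\Phi(g)+4\Lambda\|f-g\|^2/t^2$.

*Proof.* Let $D_j=\Phi(h_j)-\Phi(g)$ and $R_j=\|g-w_j\|^2$. Fix $j$, and write $\theta=\theta_j$ and $a=2\Lambda/(j+1)$, so that $a\ge\Lambda\theta$. Define the affine function
$$\ell(w)=\Phi(y_j)+\langle\nabla\Phi(y_j),w-y_j\rangle.$$
By convexity, $\ell\le\Phi$.

The point $w_{j+1}$ minimizes $\ell(w)+a\|w-w_j\|^2$ over the convex set $\mathcal K$. Expanding this quadratic around $w_{j+1}$ and using first-order optimality gives
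$$\ell(w_{j+1})+a\|w_{j+1}-w_j\|^2\le\ell(g)+aR_j-aR_{j+1}.$$
Since $h_{j+1}-y_j=\theta(w_{j+1}-w_j)$, Lemma 8(c) yields
$$\begin{aligned}
\Phi(h_{j+1})&\le\ell(h_{j+1})+\Lambda\theta^2\|w_{j+1}-w_j\|^2\\
&\le(1-\theta)\ell(h_j)+\theta\big(\ell(w_{j+1})+a\|w_{j+1}-w_j\|^2\big)\\
&\le(1-\theta)\Phi(h_j)+\theta\,\Phi(g)+\theta a(R_j-R_{j+1}).
\end{aligned}$$
Subtract $\Phi(g)$ and multiply by $(j+1)(j+2)$:
$$(j+1)(j+2)D_{j+1}\le j(j+1)D_j+4\Lambda(R_j-R_{j+1}).$$
Summing over $j$ gives $t(t+1)D_t\le4\Lambda R_0$. ∎

Suppose $f$ is $\varepsilon_0$-close to a monotone Boolean $g$. Then $\|f-g\|^2\le\varepsilon_0$, so the error term in Lemma 9 is at most
$$\frac{24\,\varepsilon_0\varepsilon_1\sqrt n}{\Delta^2t^2}\le\frac\Delta4 .$$
Together with Lemma 8(a) and (b), this shows
$$\begin{aligned}
f\text{ is }\varepsilon_0\text{-close to monotone}&\ \Longrightarrow\ \Phi(h_t)\le\varepsilon_0+\Delta/2,\\
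f\text{ is }\varepsilon_1\text{-far from monotone}&\ \Longrightarrow\ \Phi(h_t)\ge\varepsilon_0+3\Delta/4 .
\end{aligned}\tag{9}$$

### 4.4 Local evaluation

Let $B=\{0,e_1,\dots,e_n,z_1,\dots,z_M\}$. Let $B_j$ be the set of XORs of $j$ elements of $B$, with repetition allowed and $B_0=\{0\}$.

By (7), evaluating the gradient involves one application of $P$, then $L$, then $P$ again. Each application looks only at shifts by elements of $B$, and all other operations in (8) are pointwise. By induction, $h_j(x)$ and $w_j(x)$ are determined by the values of $f$ on $x\oplus B_{3j}$.

We can write $\Phi(h_t)=\mathbb E_x\,\varphi(x)$, where
$$\varphi(x)=|f(x)-Ph_t(x)|+\frac\lambda4\sum_i\big((\partial_iPh_t(x))_-\big)^2 .$$
The value $\varphi(x)$ is determined by $f$ on $x\oplus B_{3t+2}$. It satisfies $0\le\varphi(x)\le1+\lambda n/4\le n/\Delta$.

**The monotonicity tester.**

1. Draw $q=O(n^3/\Delta^4)$ independent uniform points $x^1,\dots,x^q$.
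2. Query $f$ on $\bigcup_{a=1}^q(x^a\oplus B_{3t+2})$.
3. Accept if and only if $\frac1q\sum_a\varphi(x^a)\le\varepsilon_0+5\Delta/8$.

By Hoeffding's inequality, with a suitable constant in $q$, the average in step 3 is within $\Delta/10$ of $\Phi(h_t)$ except with probability at most $2^{-n}/3$. By (9), the tester is correct. It is non-adaptive, and its number of queries is at most
$$q\,(1+n+M)^{3t+2}=(n/\Delta)^{O(t)}.$$

**The unateness tester.** For $\sigma\in\{0,1\}^n$ let $f^\sigma(x)=f(x\oplus\sigma)$. The distance of $f$ from unate is the minimum over $\sigma$ of the distance of $f^\sigma$ from monotone.

Draw $x^1,\dots,x^q$ once. For every $\sigma$, run the monotonicity tester on $f^\sigma$ with sample points $x^1\oplus\sigma,\dots,x^q\oplus\sigma$. Accept if any run accepts.

For each fixed $\sigma$, these sample points are independent and uniform. By a union bound, all $2^n$ estimates are accurate with probability at least $2/3$, and then the answer is correct.

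The run for $\sigma$ reads $f^\sigma$ on the sets $x^a\oplus\sigma\oplus B_{3t+2}$. These are exactly the values of $f$ on $x^a\oplus B_{3t+2}$. So all $2^n$ runs use the same queries to $f$, and the query bound is unchanged. This proves Theorem 2. ∎

## 5. What remains open

For constant parameters, Theorems 1 and 2 differ by a factor of $O(\log n)$ in the exponent. They do not determine the optimal joint dependence on $\varepsilon_0$ and $\varepsilon_1$. For example, when $\varepsilon_1$ is constant and $\varepsilon_0$ is small, the exponents scale as $\varepsilon_0n^{1/4}$ and $\sqrt{\varepsilon_0}\,n^{1/4}\log n$. This paper does not address tolerant junta testing, the other problem studied in [LW19].
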